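\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath,amsthm,fullpage}

\newtheorem{theorem}{Theorem}[section]
\newtheorem*{mainthm}{Main Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{question}[theorem]{Question}

\newcommand{\ba}{\mathfrak a}
\newcommand{\bb}{\mathfrak b}
\newcommand{\bn}{\mathfrak n}
\newcommand{\bp}{\mathfrak p}
\newcommand{\bP}{\mathfrak P}
\newcommand{\bM}{\mathfrak M}
\newcommand{\cC}{\mathcal C}
\newcommand{\cO}{\mathcal O}
\newcommand{\KK}{\mathbb K}
\newcommand{\LL}{\mathbb L}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\DeclareMathOperator{\fpt}{fpt}
\DeclareMathOperator{\Spec}{Spec}
\numberwithin{equation}{theorem}

\begin{document}

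\title{Rationality of $F$-pure thresholds on normal varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the $F$-pure threshold of any ideal on a normal, $F$-finite, $F$-pure scheme is rational, and that it takes finitely many values as the point varies. No $\Q$-Gorenstein hypothesis is made. The anticanonical algebra of such a scheme need not be Noetherian, but we show that its quotient by the splitting prime is always finitely generated. The result does not extend to all $F$-jumping numbers: in every positive characteristic there is a normal $F$-pure fivefold on which irrational $F$-jumping numbers accumulate.
\end{abstract}
\maketitle

\section{Introduction}

The log canonical threshold of an ideal $\ba$ on a log canonical complex variety is the largest $t$ for which $\ba^t$ is still log canonical. It can be read off from a log resolution and is therefore rational. Its counterpart in characteristic $p>0$ is the \emph{$F$-pure threshold} of Takagi and Watanabe \cite{TW}, which is defined for every ideal in an $F$-pure ring. The definition involves all iterates of Frobenius at once, and gives no reason for the threshold to be rational. It also makes no use of the canonical divisor, so there is no need for the ring to be $\Q$-Gorenstein. On a strongly $F$-regular ring the threshold is the smallest \emph{$F$-jumping number}, that is, the first value of $t$ at which the test ideal $\tau(\ba^t)$ changes.

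Blickle, Musta\c{t}\u{a} and Smith \cite{BMS} showed that $F$-jumping numbers on smooth varieties are discrete and rational. Blickle, Schwede, Takagi and Zhang \cite{BSTZ} extended this to log $\Q$-Gorenstein varieties of index prime to $p$, and Schwede and Tucker \cite{ST} to all $F$-finite log $\Q$-Gorenstein pairs. The main problem raised in \cite{BSTZ} is what happens on a normal ring that is not $\Q$-Gorenstein. Positive answers are known when the anticanonical algebra $\bigoplus_{m\geq0}R(-mK_R)$ is finitely generated \cite{KSSZ,CEMS} and for direct summands of regular rings \cite{AHN}; see also \cite{GS}. In general the answer is negative. Ajit \cite{Aj} found irrational $F$-jumping numbers, and in characteristic zero the jumping numbers of de Fernex--Hacon multiplier ideals can be irrational \cite{Ur} and can accumulate \cite{HU}.

We show that for the $F$-pure threshold the answer is positive on every normal scheme where the threshold is defined. Theorem \ref{ThmMain} gives the statement for pairs.

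\begin{mainthm}
Let $X$ be a normal, integral, $F$-finite scheme which is $F$-pure, and let $\ba\subseteq\cO_X$ be a nonzero ideal sheaf.
\begin{enumerate}
\item For every point $x\in V(\ba)$, the $F$-pure threshold $\fpt_x(\ba)$ is a rational number.
\item The function $x\mapsto\fpt_x(\ba)$ takes only finitely many values on $V(\ba)$.
\end{enumerate}
\end{mainthm}

This cannot be deduced from a general statement about the test ideals of $F$-pure rings. In Section \ref{SecExample} we construct, for every $p$, a normal $F$-pure domain of dimension five and an ideal whose $F$-jumping numbers include
\[
\frac{n+2-\sqrt{n^2+n+1}}{3},\qquad n=1,2,3,\dots.
\]
These numbers are irrational and converge to $1/2$. In particular, the anticanonical algebra of this ring is not finitely generated.

The proof of the Main Theorem rests on a weaker kind of finite generation, which always holds. As in \cite{KSSZ,CEMS}, the $p^{-e}$-linear maps on a normal ring $R$ are encoded by a single operator $\phi$ on the anticanonical algebra $S$. Near a given point there is a largest proper homogeneous ideal $\bP\subset S$ preserved by $\phi$, the analog of the splitting prime of Aberbach and Enescu \cite{AE}. This is set up in Section \ref{SecAlgebra}. The $F$-pure thresholds of $R$ at that point depend only on $S/\bP$, and we prove in Section \ref{SecFG} that \emph{$S/\bP$ is a finitely generated $R$-algebra}. It carries a strongly $F$-regular log $\Q$-Gorenstein pair, to which the results of \cite{BSTZ,ST} apply. In Section \ref{SecRat} we deduce discreteness and rationality for all jumping numbers along a minimal center of $F$-purity, and with it the Main Theorem.

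Finite generation comes from a determinant. Let $T=S/\bP$, and let $Q$ be a large power of $p$. We show that $T^{1/Q}$ has finite rank $Q^d$, and that locally a fixed proportion of this rank splits off as a free summand. This is the positivity of the $F$-signature \cite{AL}, proved without assuming that $T$ is Noetherian. An element $g$ of large degree acts on $T^{1/Q}$ with determinant $g^{Q^{d-1}}$, and every row belonging to the free summand has entries in the irrelevant ideal $T_+$. So $g$ vanishes along $T_+$ to an order proportional to $Q$. The Brian\c{c}on--Skoda argument of Hochster and Huneke \cite{HH} then puts $g$ in $T_+^2$. We use neither resolution of singularities nor the minimal model program. The limits of the method are discussed in Section \ref{SecQuestions}.

\section{Notation and preliminaries on $F$-singularities}

Schemes are Noetherian. The graded rings $S$ and $T$ introduced later are not assumed to be Noetherian. If $Q$ is a power of $p$, an additive map $\psi$ is \emph{$Q^{-1}$-linear} if $\psi(r^Qs)=r\psi(s)$. Such a map on a ring extends uniquely to every localization.

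Our results are local, so we fix an $F$-finite Noetherian normal domain $R$ with fraction field $\KK$. It has finite Krull dimension \cite{Ku}. We also fix an effective $\Q$-divisor $\Delta$ on $\Spec R$ whose coefficients have denominators prime to $p$, and a power $q>1$ of $p$ such that $(q-1)\Delta$ is integral. We do not assume that $K_R+\Delta$ is $\Q$-Cartier. For the Main Theorem take $\Delta=0$ and $q=p$.

For $j\geq1$ let $\cC_j$ be the set of $q^{-j}$-linear maps $\psi\colon\KK\to\KK$ with $\psi\bigl(R((q^j-1)\Delta)\bigr)\subseteq R$. For an ideal $J$ put $\cC_j(J)=\sum_{\psi\in\cC_j}\psi(J)$. These ideals commute with localization, and for any ideal $\bb$ they satisfy
\[
\cC_i\bigl(\bb\,\cC_j(J)\bigr)\subseteq\cC_{i+j}\bigl(\bb^{[q^j]}J\bigr).\tag{$\ast$}
\]

\begin{definition}
Let $\ba\subseteq R$ be a nonzero ideal, $t\geq0$ a real number and $x\in\Spec R$.
\begin{enumerate}
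\item An ideal $J$ is \emph{compatible} if $\cC_j(J)\subseteq J$ for all $j$. The pair $(R,\Delta)$ is \emph{strongly $F$-regular} if $0$ and $R$ are the only compatible ideals.
\item The triple $(R,\Delta,\ba^t)$ is \emph{sharply $F$-pure at $x$} if $\cC_j(\ba^{\lceil t(q^j-1)\rceil})\not\subseteq x$ for some $j$. For $t=0$ we say that $(R,\Delta)$ is sharply $F$-pure at $x$. If also $\Delta=0$, this is $F$-purity.
\item If $(R,\Delta)$ is sharply $F$-pure at $x$, the \emph{$F$-pure threshold} $\fpt_x(\Delta;\ba)$ is the supremum of those $t$ for which $(R,\Delta,\ba^t)$ is sharply $F$-pure at $x$.
\item The \emph{test ideal} $\tau(R;\Delta,\ba^t)$ is the smallest nonzero ideal $J$ with $\cC_j(\ba^{\lceil t(q^j-1)\rceil}J)\subseteq J$ for all $j$. A number $t>0$ is an \emph{$F$-jumping number} if $\tau(R;\Delta,\ba^{t})\neq\tau(R;\Delta,\ba^{s})$ for all $s<t$.
\end{enumerate}
\end{definition}

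These are the usual notions, and $\tau$ is the big test ideal. As is standard, restricting to powers of $q$ does not change them; see \cite{Sch09,Sch11,BSTZ}. One family of ideals governs both the threshold and the test ideal:
\[
\rho(\ba^t)=\sum_{j\geq1}\cC_j\bigl(\ba^{\lceil tq^j\rceil}\bigr).
\]

\begin{lemma}\label{LemRho}
\begin{enumerate}
\item If $(R,\Delta)$ is sharply $F$-pure at $x$, then
\[
\fpt_x(\Delta;\ba)=\sup\{t\geq0:\rho(\ba^t)\not\subseteq x\}.
\]
If $\ba\subseteq x$ is generated by $\mu$ elements, this number is at most $\mu$.
\item If $(R,\Delta)$ is strongly $F$-regular, then $\tau(R;\Delta,\ba^t)=\rho(\ba^t)$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Localize at $x$. If $\rho(\ba^t)=R$, then $(R,\Delta,\ba^t)$ is sharply $F$-pure. Conversely, suppose that $\cC_j(\ba^{\lceil t(q^j-1)\rceil})=R$. By $(\ast)$ the same holds with $2j$ in place of $j$, and hence for arbitrarily large $j$. So $\rho(\ba^s)=R$ for all $s<t$. The bound follows from $\ba^{\mu q^j}\subseteq\ba^{[q^j]}$, which gives $\rho(\ba^\mu)\subseteq\ba$.

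(2) By $(\ast)$, the nonzero ideal $\rho(\ba^t)$ has the stability property that defines $\tau$. Let $J$ be any nonzero ideal with this property. The ideal $\sum_i\cC_i(J)$ is nonzero and compatible, so it is $R$. Therefore
\[
\cC_j\bigl(\ba^{\lceil tq^j\rceil}\bigr)=\sum_i\cC_j\bigl(\ba^{\lceil tq^j\rceil}\cC_i(J)\bigr)\subseteq\sum_i\cC_{i+j}\bigl(\ba^{\lceil tq^{i+j}\rceil}J\bigr)\subseteq J.\qedhere
\]
\end{proof}

We rely on two theorems from the literature.

\begin{theorem}[\cite{BSTZ,ST}]\label{ThmQGor}
Let $T$ be an $F$-finite Noetherian normal domain and $\Delta_T$ an effective $\Q$-divisor such that $K_T+\Delta_T$ is $\Q$-Cartier. For every nonzero ideal $\bb\subseteq T$, the $F$-jumping numbers of $\tau(T;\Delta_T,\bb^t)$ are rational and have no accumulation point.
\end{theorem}

Recall also that $\tau(T;\Delta_T,\bb^{t})=\tau(T;\Delta_T,\bb^{t+\epsilon})$ for $0<\epsilon\ll1$. We apply the theorem only with index prime to $p$. Thus \cite{BSTZ} suffices when $R$ is essentially of finite type over an $F$-finite field or $\ba$ is principal.

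\begin{theorem}[{\cite[Section 5]{Sch09}; see also \cite{KM}}]\label{ThmCenters}
If $\psi\colon R\to R$ is a surjective $q^{-1}$-linear map, then only finitely many ideals $J$ satisfy $\psi(J)\subseteq J$.
\end{theorem}

The next lemma is the pigeonhole step in the tight closure proof of the Brian\c{c}on--Skoda theorem \cite{HH}.

\begin{lemma}\label{LemSkoda}
Let $B$ be a Noetherian local domain of characteristic $p$ and dimension at most $\ell$, and let $\bb$ be a nonzero proper ideal. There is $0\neq c\in B$ with $c\,\bb^{(\ell+1)N}\subseteq(\bb^2)^{[N]}$ for every power $N$ of $p$.
\end{lemma}

\begin{proof}
Let $B'$ be the localization of $B[y]$ at the extension of the maximal ideal. Its residue field is infinite, so $\bb B'$ has a reduction $J$ generated by $\ell$ elements. Choose $r$ with $\bb^{r+k}B'\subseteq J^k$ for all $k$, and take $0\neq c\in\bb^r$. If $a_1+\dots+a_\ell=(\ell+1)N$, then $\sum\lfloor a_i/N\rfloor\geq2$. Hence
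\[
c\,\bb^{(\ell+1)N}B'\subseteq J^{(\ell+1)N}\subseteq(\bb^2)^{[N]}B'.
\]
The inclusion descends to $B$ by faithful flatness.
\end{proof}

\section{The anticanonical algebra and its Cartier operator}\label{SecAlgebra}

In this section we replace the sets $\cC_j$ by the iterates of one operator on a graded ring, and then pass to a quotient on which that operator preserves no nontrivial ideal.

\subsection{A single operator}
Fix a nonzero $q^{-1}$-linear map $\Phi\colon\KK\to\KK$. Every $q^{-j}$-linear map on $\KK$ is $\Phi^j(u\,\cdot)$ for a unique $u\in\KK$. Put $d_0=0$ and
\[
d_j=1+q+\dots+q^{j-1}<q^j.
\]

\begin{lemma}\label{LemD}
There is a Weil divisor $D$ on $\Spec R$ such that $\cC_j=\{\Phi^j(u\,\cdot):u\in R(d_jD)\}$ for all $j\geq1$. Moreover $\Phi\bigl(R((qm+1)D)\bigr)\subseteq R(mD)$ for all $m$.
\end{lemma}

\begin{proof}
Since $R$ is normal, both assertions can be checked on its localizations $V$ at height one primes. Let $\pi$ be a uniformizer of $V$, and let $b$ be the corresponding coefficient of $(q-1)\Delta$. The $q^{-1}$-linear maps $V\to V$ form a free module of rank one under premultiplication. If $\Psi$ is a generator, then by Hom-tensor adjunction $\Psi^j$ generates the $q^{-j}$-linear maps. So the localization of $\cC_j$ is generated by $\Psi^j(\pi^{bd_j}\cdot)$, which is the $j$th iterate of $\Psi(\pi^b\cdot)$. Write $\Psi(\pi^b\cdot)=\Phi(u_V\cdot)$. The $j$th iterate is then $\Phi^j(u_V^{d_j}\cdot)$.

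The set of $u$ with $\Phi(u\,\cdot)\in\cC_1$ is a nonzero finitely generated $R$-submodule of $\KK$, so $u_V$ is a unit for almost all $V$. Define $D$ by $R(D)V=u_VV$. This proves the first assertion. The second follows from $\Phi(u_V^{qm+1}V)=u_V^m\Phi(u_VV)\subseteq u_V^mV$.
\end{proof}

By duality $D$ is locally linearly equivalent to $(1-q)(K_R+\Delta)$. We call
\[
S=\bigoplus_{m\geq0}R(mD)\,z^m\subseteq\KK[z]
\]
the \emph{anticanonical algebra}. Each $S_m$ is a finite $R$-module. Define a $q^{-1}$-linear map on $\KK[z]$ by
\[
\phi(uz^m)=\begin{cases}\Phi(u)\,z^{(m-1)/q}&\text{if }m\equiv1\pmod q,\\ 0&\text{otherwise.}\end{cases}
\]
Lemma \ref{LemD} gives the following at once.

\begin{proposition}\label{PropPhi}
We have $\phi(S)\subseteq S$. The iterate $\phi^j$ maps $S_{q^jm+d_j}$ to $S_m$ and kills all degrees not congruent to $d_j$ modulo $q^j$. For every ideal $J\subseteq R$ and $j\geq1$, the ideal $\phi^j(JS)$ is homogeneous and its degree zero part is $\cC_j(J)$.\qed
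\end{proposition}

\subsection{The splitting prime}
An ideal $I\subseteq S$ is \emph{$\phi$-stable} if $\phi(I)\subseteq I$.

\begin{proposition}\label{PropP}
Suppose that $(R,\Delta)$ is sharply $F$-pure at $x$. After replacing $R$ by $R[1/h]$ for some $h\notin x$, the following hold.
\begin{enumerate}
\item There is $\sigma\in S_1$ with $\phi(\sigma)=1$.
\item There is a largest proper homogeneous $\phi$-stable ideal $\bP\subset S$.
\item Its degree zero part $\bp$ is the largest proper compatible ideal of $R$, and $\bp\subseteq x$.
\end{enumerate}
\end{proposition}

\begin{proof}
After inverting an element outside $x$ we have $\cC_j(R)=R$ for some $j$. Then $1\in\phi^j(S)\subseteq\phi(S)$, which gives (1). The map $\phi(\sigma\,\cdot)$ restricts to a surjective element of $\cC_1$. By Theorem \ref{ThmCenters} there are finitely many compatible ideals. From each one that is not contained in $x$ choose an element outside $x$, and invert the product. A compatible ideal of the localization contracts to a compatible ideal. So every proper compatible ideal is now contained in $x$.

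The degree zero part of a homogeneous $\phi$-stable ideal is compatible. Hence the sum $\bP$ of all proper homogeneous $\phi$-stable ideals has degree zero part inside $x$, and is proper. Finally, a compatible ideal $J$ is the degree zero part of the $\phi$-stable ideal $\sum_{j\geq0}\phi^j(JS)$. If $J$ is proper, it therefore lies in $\bp$.
\end{proof}

Until the end of Section \ref{SecFG} we assume the conclusions of Proposition \ref{PropP}, and we put
\[
T=S/\bP,\qquad T_0=R/\bp,\qquad T_+=\bigoplus_{m>0}T_m.
\]
The map $\phi$ descends to $T$, where the only homogeneous $\phi$-stable ideals are $0$ and $T$.

\begin{lemma}\label{LemSimple}
Let $\bn$ be a prime of $T_0$, and put $\bM=\bn\oplus T_+$.
\begin{enumerate}
\item For every $0\neq c\in T$ there is $a\in T_0\setminus\bn$ such that $a\in\phi^j(cT)$ for all $j\gg0$.
\item The ring $T$ is a domain.
\item Let $I\subseteq T_\bM$ be an ideal, and let $c,f\in T_\bM$ with $c\neq0$. If $cf^N\in I^{[N]}$ for all large powers $N$ of $q$, then $f\in I$.
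\end{enumerate}
\end{lemma}

\begin{proof}
(1) Let $c_1$ be a nonzero homogeneous component of $c$. The ideal $\sum_{j\geq0}\phi^j(c_1T)$ is nonzero, homogeneous and $\phi$-stable, so it is $T$. Hence $\phi^j(yc_1)=a\in T_0\setminus\bn$ for some $j$ and some homogeneous $y$. Since
\[
\phi^{j+1}\bigl((\sigma a^{q-1})^{q^j}yc_1\bigr)=\phi(\sigma a^q)=a,
\]
such a $y$ exists for every larger $j$, with the same $a$. Suppose $q^j$ exceeds the degrees of all components of $c$. Then the other components of $yc$ have degrees not congruent to $d_j$ modulo $q^j$, so $\phi^j(yc)=a$.

(2) Let $c,c'\neq0$. By (1) we have $\phi^j(yc)=a$ and $\phi^j(y'c')=a'$ for some $j$, $y$, $y'$ and some $a,a'\in T_0\setminus\bn$. Then
\[
\phi^{2j}\bigl(yc\,(a^{q^j-1}y'c')^{q^j}\bigr)=\phi^j(a^{q^j}y'c')=aa'\neq0,
\]
so $cc'\neq0$.

(3) We may assume $c\in T$. Choose $j$ large and $y$ with $\phi^j(yc)=a$ as in (1). Applying $\phi^j(y\,\cdot)$ to $cf^{q^j}\in I^{[q^j]}$ gives $af\in I$, and $a$ is a unit of $T_\bM$.
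\end{proof}

\section{Finite generation modulo the splitting prime}\label{SecFG}

\begin{theorem}\label{ThmFG}
The ring $T=S/\bP$ is a finitely generated $R$-algebra.
\end{theorem}

The proof needs two propositions. The first produces many splittings of $T$, and the second turns them into orders of vanishing.

\subsection{Large free summands}
Let $\LL$ be the fraction field of $T$. As $S$ need not be Noetherian, it is not even clear that $\LL$ is $F$-finite. For Noetherian rings the next statement amounts to the positivity of the $F$-signature \cite{AL} and of the $F$-splitting ratio \cite{BST}. Splittings indexed by monomials are also used in \cite{AA}, where they come from Hasse--Schmidt derivations.

\begin{proposition}\label{PropFree}
The degree $[\LL:\LL^p]=p^d$ is finite. For every prime $\bn$ of $T_0$ there are $a\in T_0\setminus\bn$ and $i\geq1$ with the following property. For each $j\geq1$ there are elements $v_\alpha,w_\alpha\in T$, indexed by a set of size $q^{jd}$, such that
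\[
\phi^{i+j}(v_\beta w_\alpha)=a\,\delta_{\alpha\beta}.
\]
\end{proposition}

\begin{proof}
Let $s_1,\dots,s_r\in T$ be $p$-independent in $\LL$. The monomials $s^\alpha$ with $\alpha\in\{0,\dots,q-1\}^r$ are then linearly independent over $\LL^q$. We claim that the map
\[
\LL\longrightarrow\LL^{\oplus q^r},\qquad y\longmapsto\bigl(\phi(ys^\alpha)\bigr)_\alpha
\]
is surjective. Its image is an $\LL$-subspace. If a linear form with coefficients $\lambda_\alpha$ vanishes on it, then $\phi\bigl(y\sum\lambda_\alpha^qs^\alpha\bigr)=0$ for all $y\in\LL$. Since $\phi\neq0$, this forces $\sum\lambda_\alpha^qs^\alpha=0$, so all $\lambda_\alpha$ vanish. This proves the claim. Clearing denominators by a $q$th power, we find $y_\beta\in T$ and $0\neq c\in T$ with $\phi(y_\beta s^\alpha)=c\,\delta_{\alpha\beta}$.

Put $\theta_\beta=\phi(c^{q-2}y_\beta\,\cdot)$. For $\alpha,\beta\in\{0,\dots,q-1\}^r$ and $\gamma\in\Z_{\geq0}^r$ we have
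\[
\theta_\beta\bigl(c^2s^{\alpha+q\gamma}\bigr)=\phi\bigl((cs^\gamma)^qy_\beta s^\alpha\bigr)=\delta_{\alpha\beta}\,c^2s^\gamma.
\]
Thus $\theta_\beta$ tests and removes the last base $q$ digit of the exponent, and leaves the factor $c^2$ unchanged. Now let $\alpha,\beta\in\{0,\dots,q^j-1\}^r$, and write $\beta=\beta_0+q\beta_1+\dots+q^{j-1}\beta_{j-1}$ in base $q$. Then
\[
\theta_{\beta_{j-1}}\circ\dots\circ\theta_{\beta_0}\,(c^2s^\alpha)=c^2\,\delta_{\alpha\beta}.
\]
By Lemma \ref{LemSimple} there are $i\geq1$ and $y\in T$ with $\phi^i(yc^2)=a\in T_0\setminus\bn$. These do not depend on $j$. The composite of $\phi^i(y\,\cdot)$ with the map just displayed has the form $\phi^{i+j}(v_\beta\,\cdot)$ with $v_\beta\in T$. Taking $w_\alpha=c^2s^\alpha$, we obtain $q^{jr}$ pairs of elements with $\phi^{i+j}(v_\beta w_\alpha)=a\,\delta_{\alpha\beta}$.

It remains to bound $r$. Lift $v_\beta$ and $w_\alpha$ to elements $\tilde v_\beta,\tilde w_\alpha$ of $S$. The matrix $\bigl(\phi^{i+j}(\tilde v_\beta\tilde w_\alpha)\bigr)$ has nonzero determinant, because this is so modulo $\bP$. Hence the $\tilde w_\alpha$ are linearly independent over $\KK(z)^{q^{i+j}}$. If $[\KK:\KK^p]=p^n$, we get
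\[
q^{jr}\leq q^{(i+j)(n+1)}\qquad\text{for all }j,
\]
so $r\leq n+1$. Since $T$ generates $\LL$ over $\LL^p$, a maximal $p$-independent subset of $T$ is a finite $p$-basis of $\LL$. Applying the construction to it, with $r=d$, finishes the proof.
\end{proof}

\subsection{The determinant of a multiplication map}
The following statement holds for any domain, Noetherian or not.

\begin{proposition}\label{PropDet}
Let $B$ be a domain of characteristic $p$ whose fraction field $\LL$ satisfies $[\LL:\LL^p]=p^d<\infty$. Let $Q$ be a power of $p$ and let $A\geq1$. Suppose that $\psi_1,\dots,\psi_A\colon B\to B$ are $Q^{-1}$-linear, and that $\psi_\beta(w_\alpha)=\delta_{\alpha\beta}$ for some $w_1,\dots,w_A\in B$. Let $g\in B$, and let $\bb$ be an ideal containing $\psi_\beta(gB)$ for all $\beta$. Then there is $0\neq c\in B$ such that
\[
c\,g^{kQ^d}\in\bb^{kQA}\qquad\text{for all }k\geq1.
\]
\end{proposition}

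\begin{proof}
The $B$-module $M=B^{1/Q}$ is torsion free of rank $r=Q^d$. The maps $\psi_\beta$ define a $B$-linear surjection $M\to B^{\oplus A}$. Thus $M=B^{\oplus A}\oplus M'$, where the kernel $M'$ has rank $r-A$. By hypothesis,
\begin{equation}\label{EqInclusion}
g^{1/Q}M\subseteq\bb^{\oplus A}\oplus M'.
\end{equation}

Let $b_1,\dots,b_r\in B$ be a basis of $\LL$ over $\LL^Q$. Since $\psi_1\neq0$, the map $f^{1/Q}\mapsto(\psi_1(b_lf))_l$ embeds $M$ in $B^{\oplus r}$. For a submodule $N\subseteq M$, let $\det N\subseteq B$ be the ideal generated by the determinants of all $r$-tuples of elements of $N$. Then $\mathfrak d=\det M$ is nonzero.

Consider a linearly independent $r$-tuple, each of whose members lies in $B^{\oplus A}$ or in $M'$. Exactly $A$ of them lie in $B^{\oplus A}$. By multilinearity, it follows that
\[
\det(\bb^{\oplus A}\oplus M')\subseteq\bb^A\,\mathfrak d.
\]
On the other hand $\det(g^{1/Q}M)=\nu\,\mathfrak d$, where $\nu$ is the norm of $g^{1/Q}$ from $\LL^{1/Q}$ to $\LL$. This extension is purely inseparable of degree $r$, so $\nu=(g^{1/Q})^r$.

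Now \eqref{EqInclusion} gives $\nu\,\mathfrak d\subseteq\bb^A\mathfrak d$. By induction $\nu^m\mathfrak d\subseteq\bb^{mA}\mathfrak d\subseteq\bb^{mA}$ for all $m$. Take $m=kQ$ and any nonzero $c\in\mathfrak d$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{ThmFG}]
Each $T_m$ is a finite $T_0$-module, so it suffices to show that $T_m\subseteq T_+^2$ for $m\gg0$. Since $\Spec T_0$ is quasi-compact, it is enough to do this on a neighborhood of each prime $\bn$. Take $d$, $a$ and $i$ from Proposition \ref{PropFree}, and invert $a$. We keep the name $T$ for the localized ring. Put $\ell=\dim R+1$, and choose $j$ so large that
\[
\lambda=q^{i+j-id}\geq\ell+1.
\]
Put $Q=q^{i+j}$ and $A=q^{jd}$, so that $QA=\lambda Q^d$. Let $g$ be a nonzero homogeneous element of degree at least $Q$. We will show that $g\in T_+^2$.

The map $\phi^{i+j}$ sends only the degree $d_{i+j}<Q$ to degree zero. Hence $\phi^{i+j}(gT)\subseteq T_+$. We may therefore apply Proposition \ref{PropDet} with $\psi_\beta=a^{-1}\phi^{i+j}(v_\beta\,\cdot)$ and $\bb=T_+$. It gives $0\neq c\in T$ such that
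\begin{equation}\label{EqOrder}
c\,g^N\in T_+^{\lambda N}\qquad\text{for all large powers $N$ of $q$.}
\end{equation}
The ideal $(T_+^2:g)$ is homogeneous. So it suffices to prove that $g\in T_+^2T_\bM$ whenever $\bM=\bn'\oplus T_+$ for a prime $\bn'$ of $T_0$.

Fix $N$ as in \eqref{EqOrder}, and put $f=cg^N$. The relation \eqref{EqOrder} involves finitely many elements of $T$. Thus $f\in B_+^{\lambda N}$ for the Noetherian subring $B=T_0[T_1,\dots,T_m]$, where $m$ is large. This ring is a localization of a quotient of $R[S_1,\dots,S_m]\subseteq\KK[z]$, so $\dim B\leq\ell$ by the dimension inequality. Apply Lemma \ref{LemSkoda} to the ideal generated by $B_+$ in $B_{\bM\cap B}$. Since $\lambda\geq\ell+1$, we find $c'\neq0$ such that
\[
c'f^{N'}\in(T_+^2)^{[NN']}\,T_\bM\qquad\text{for all powers $N'$ of $q$.}
\]
Here $c'$ depends on $N$ but not on $N'$. By Lemma \ref{LemSimple}(3),
\[
cg^N=f\in(T_+^2)^{[N]}\,T_\bM.
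\]
This holds for all large $N$, with the same $c$. A second application of Lemma \ref{LemSimple}(3) gives $g\in T_+^2T_\bM$.
\end{proof}

\section{Discreteness and rationality}\label{SecRat}

Theorem \ref{ThmFG} yields a form of $F$-adjunction \cite{Sch09} for pairs that are not log $\Q$-Gorenstein. Along its minimal center of $F$-purity, such a pair is the degree zero part of a log $\Q$-Gorenstein pair.

\begin{theorem}\label{ThmAdjunction}
Suppose that $(R,\Delta)$ is sharply $F$-pure at $x$. After inverting an element outside $x$, there is a largest proper compatible ideal $\bp$, which is a prime contained in $x$, and there is a pair $(T,\Delta_T)$ with the following properties.
\begin{enumerate}
\item $T$ is a normal graded domain, finitely generated over $T_0=R/\bp$.
\item $(T,\Delta_T)$ is strongly $F$-regular and $(q-1)(K_T+\Delta_T)$ is Cartier.
\item For every ideal $\ba\not\subseteq\bp$ and every $t\geq0$,
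\[
\rho(\ba^t)\,T_0=\tau\bigl(T;\Delta_T,(\ba T)^t\bigr)\cap T_0.
\]
\end{enumerate}
In particular, the values of $t$ at which $\rho(\ba^t)+\bp$ changes are rational and have no accumulation point.
\end{theorem}

\begin{proof}
Take $\bp$ and $T=S/\bP$ from Proposition \ref{PropP}. By Lemma \ref{LemSimple}(2) and Theorem \ref{ThmFG}, $T$ is a domain of finite type over $R$. It is therefore Noetherian and $F$-finite, and $\bp$ is prime. Let $0\neq c\in T$. By Lemma \ref{LemSimple}(1), at each prime of $T$ some map $\phi^j(y\,\cdot)$ sends $c$ to a unit. So $T$ is strongly $F$-regular, and in particular normal.

We use the correspondence between $q^{-1}$-linear maps and divisors \cite[Section 2]{BSTZ}. It attaches to $\phi$ an effective $\Q$-divisor $\Delta_T$ with $(q-1)(K_T+\Delta_T)$ Cartier. The set $\cC_j$ of the pair $(T,\Delta_T)$ consists of the maps $\phi^j(y\,\cdot)$ with $y\in T$. By the previous paragraph this pair is strongly $F$-regular. Lemma \ref{LemRho}(2) now gives
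\[
\tau\bigl(T;\Delta_T,(\ba T)^t\bigr)=\sum_{j\geq1}\phi^j\bigl(\ba^{\lceil tq^j\rceil}T\bigr).
\]
By Proposition \ref{PropPhi} the right side is homogeneous, with degree zero part $\rho(\ba^t)T_0$. The last assertion follows from Theorem \ref{ThmQGor}.
\end{proof}

The Main Theorem is the case $\Delta=0$ of the next result.

\begin{theorem}\label{ThmMain}
Let $X$ be a normal, integral, $F$-finite scheme, and let $\Delta$ be an effective $\Q$-divisor whose coefficients have denominators prime to $p$. Suppose that $(X,\Delta)$ is sharply $F$-pure at every point, and let $\ba$ be a nonzero ideal sheaf. Then
\[
\{\fpt_x(\Delta;\ba):x\in V(\ba)\}
\]
is a finite set of rational numbers.
\end{theorem}

\begin{proof}
Let $x\in V(\ba)$. By Noetherian induction, it suffices to find a neighborhood of $x$ in $\overline{\{x\}}$ on which the threshold takes finitely many values, all rational. Choose an affine neighborhood $\Spec R$ of $x$ in $X$ as in Theorem \ref{ThmAdjunction}, and suppose that $\ba$ is generated there by $\mu$ elements. Let $x'\supseteq x$ be a prime of $R$. Then $\bp\subseteq x'$ and $\ba\subseteq x'$.

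If $\ba\subseteq\bp$, then $\rho(\ba^t)\subseteq\bp$ for all $t>0$, so $\fpt_{x'}(\Delta;\ba)=0$. Otherwise Lemma \ref{LemRho}(1) and Theorem \ref{ThmAdjunction}(3) give
\[
\fpt_{x'}(\Delta;\ba)=\sup\bigl\{t\geq0:\tau\bigl(T;\Delta_T,(\ba T)^t\bigr)\cap T_0\not\subseteq x'/\bp\bigr\}\leq\mu.
\]
Test ideals are constant to the right of each $t$. So this supremum is either $0$ or an $F$-jumping number of $(T,\Delta_T,\ba T)$. That triple does not depend on $x'$. By Theorem \ref{ThmQGor} it has finitely many $F$-jumping numbers in $[0,\mu]$, and they are rational.
\end{proof}

When the minimal center is the whole space, Theorem \ref{ThmAdjunction} controls the test ideal itself.

\begin{corollary}\label{CorSFR}
In the situation of Theorem \ref{ThmMain}, suppose that $(X,\Delta)$ is strongly $F$-regular. Then all $F$-jumping numbers of $\tau(X;\Delta,\ba^t)$ are rational, and they have no accumulation point.
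\end{corollary}

\begin{proof}
Cover $X$ by finitely many charts as in Theorem \ref{ThmAdjunction}. On each one $\bp=0$, and $\tau(R;\Delta,\ba^t)=\rho(\ba^t)$ by Lemma \ref{LemRho}(2).
\end{proof}

\section{Other $F$-jumping numbers of $F$-pure rings}\label{SecExample}

We now show that Corollary \ref{CorSFR} fails for $F$-pure rings. The source of the failure is the round nef cone of a product of elliptic curves, which Hacon and Urbinati \cite{HU} use to make jumping numbers accumulate in characteristic zero. They pass to a ramified double cover. We stay on the abelian surface and add a grading, so that the ring remains $F$-pure.

Let $k$ be an algebraically closed field of characteristic $p$, let $E$ be an ordinary elliptic curve over $k$, and put $Y=E\times E$. Let $G_1=\{0\}\times E$ and $G_2=E\times\{0\}$, and let $G_3$ be the diagonal. Then $G_i^2=0$, and $G_i\cdot G_j=1$ for $i\neq j$. Put
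\[
H_1=3G_1,\qquad H_2=3(G_1+G_2),\qquad H_3=3(G_1+G_2+G_3).
\]
The first divisor is base point free and the other two are very ample. For $u\in\Z^3$ write $H_u=\sum u_iH_i$ and $\widetilde R_u=H^0(Y,\cO_Y(H_u))\chi^u$. Define
\[
R=\bigoplus_{u\in\Z_{\geq0}^3}\widetilde R_u\ \subseteq\ \widetilde R=\bigoplus_{u\in\Z^3}\widetilde R_u,\qquad\ba=R_{(0,0,1)}\cdot R.
\]
The ring $R$ is a normal domain of dimension five. It is finitely generated over $k$ because the $H_i$ are base point free.

\begin{theorem}\label{ThmExample}
The ring $R$ is $F$-pure. For every integer $n\geq1$, the irrational number
\[
t_n=\frac{n+2-\sqrt{n^2+n+1}}{3}
\]
is an $F$-jumping number of $\tau(R;\ba^t)$. These numbers accumulate at $1/2$.
\end{theorem}

\begin{proof}
\emph{Step 1: the $p^{-e}$-linear maps on $R$.}
Since $Y$ is ordinary and $\omega_Y$ is trivial, there is a Frobenius splitting $\theta$ of $Y$ that generates the sheaf of $p^{-1}$-linear maps on $\cO_Y$. Put $\Theta(f\chi^u)=\theta(f)\chi^{u/p}$ if $u\in p\Z^3$, and $\Theta(f\chi^u)=0$ otherwise. Then $\Theta$ preserves $\widetilde R$ and $R$, and $\Theta(1)=1$. So $R$ is $F$-pure.

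The torus bundle $U=\Spec_Y\bigoplus_{u\in\Z^3}\cO_Y(H_u)\chi^u$ is smooth, with ring of global functions $\widetilde R$. It is covered by the affine open sets $U_c=\Spec R[1/c]$ for $0\neq c\in R_{(1,1,1)}$. Locally over $Y$, the map $\Theta$ is the product of $\theta$ with the standard splitting of a torus. Hence $\Theta^e$ generates the sheaf of $p^{-e}$-linear maps on $\cO_U$. It follows that every $p^{-e}$-linear map $R\to R$ equals $\Theta^e(w\,\cdot)$ for some $w\in\widetilde R$.

Conversely, let $w\in\widetilde R_v$ with all $v_i>-p^e$. Then $\Theta^e(wR)\subseteq R$, because the weights that occur are integer vectors with entries greater than $-1$.

\emph{Step 2: the test ideal.}
For any nonzero $c$ in the big test ideal $\tau(R)$ we have
\begin{equation}\label{EqTau}
\tau(R;\ba^t)=\sum_{e\geq0}\sum_\psi\psi\bigl(c\,\ba^{\lceil tp^e\rceil}\bigr),
\end{equation}
where $\psi$ runs over the $p^{-e}$-linear maps $R\to R$; see \cite[Section 3.1]{BSTZ}. Since $U$ is smooth, $\tau(R)$ contains a power of the ideal generated by $R_{(1,1,1)}$. As $H_{(1,1,1)}$ is very ample, $\tau(R)$ contains $R_{(N,N,N)}$ for $N\gg0$.

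By Fujita's vanishing theorem \cite{Fu}, applied to the ideal of the diagonal in $Y\times Y$, there is an ample divisor $H$ on $Y$ such that
\begin{equation}\label{EqMult}
H^0(M_1)\otimes H^0(M_2)\to H^0(M_1+M_2)\text{ is onto if $M_1-H$ and $M_2-H$ are nef.}
\end{equation}
Fix $N$ such that $R_{(N,N,N)}\subseteq\tau(R)$ and $H_{(N,N,N)}-H$ is nef. Let $u=(n,1,0)$ and $0<t<1$. We claim that $R_u\subseteq\tau(R;\ba^t)$ if $H_u-tH_3$ is ample, and that $R_u\cap\tau(R;\ba^t)=0$ otherwise.

Suppose that $R_u\cap\tau(R;\ba^t)\neq0$. Apply \eqref{EqTau} with $c\in R_{(N,N,N)}$. By Step 1, for some $e$ the ideal $c\,\ba^{\lceil tp^e\rceil}\widetilde R$ contains a nonzero element of weight $p^eu$. Hence $\widetilde R_v\neq0$ for
\[
v=p^eu-(0,0,\lceil tp^e\rceil)-(N,N,N).
\]
Effective divisors on $Y$ are nef. So
\[
p^e(H_u-tH_3)=H_v+(\lceil tp^e\rceil-tp^e)H_3+H_{(N,N,N)}
\]
is ample.

Conversely, suppose that $H_u-tH_3$ is ample. Take $e\gg0$, put $b=\lceil tp^e\rceil$, and define $v$ as above. Then $H_v-H$ and $bH_3-H$ are nef, and $R_{(0,0,b)}\subseteq\ba^b$. Also $v_i>-p^e$ for all $i$, since $t<1$. By \eqref{EqMult},
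\[
\widetilde R_v\cdot R_{(0,0,b)}\cdot R_{(N,N,N)}=R_{p^eu}.
\]
By Step 1 and \eqref{EqTau}, the test ideal contains $\Theta^e(R_{p^eu})$. This is $R_u$, because $\Theta^e(f^{p^e})=f$. The claim follows.

\emph{Step 3: the ample threshold.}
We have
\[
H_u-tH_3=3\bigl((n+1-t)G_1+(1-t)G_2-tG_3\bigr),
\]
and its self-intersection is $18\bigl(3t^2-2(n+2)t+n+1\bigr)$. The smaller root of this polynomial is $t_n$, and $0<t_n<1/2$. The ample cone of an abelian surface is a connected component of the set of classes with positive square. As $H_u$ and $H_3$ are ample, $H_u-tH_3$ is ample exactly when $t<t_n$. Since $R_u\neq0$, Step 2 shows that $t_n$ is an $F$-jumping number. It is irrational because $n^2<n^2+n+1<(n+1)^2$, and $t_n\to1/2$.
\end{proof}

\section{Further questions and remarks}\label{SecQuestions}

\begin{remark}
The anticanonical algebra of the ring in Theorem \ref{ThmExample} is not finitely generated, since otherwise its $F$-jumping numbers would be rational by \cite{CEMS}. So the passage to $S/\bP$ in Theorem \ref{ThmFG} is necessary. In that example the jumps at $t_n$ take place inside $\tau(R)$, which is contained in the splitting prime at the vertex. This is why Theorem \ref{ThmAdjunction} does not see them.
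\end{remark}

\begin{remark}
Normality is used in Lemma \ref{LemD}, to realize the sets $\cC_j$ as graded pieces of one commutative ring. On a non-normal ring the $p^{-e}$-linear maps can be subject to conditions in higher codimension, and our argument does not apply. It also does not cover boundaries with $p$ in the denominator of a coefficient.
\end{remark}

\begin{question}
Let $R$ be a normal $F$-finite $F$-pure local domain with closed point $x$, and let $\ba$ be a nonzero proper ideal. Is there a sharply $F$-pure pair $(R,\Delta)$ with $K_R+\Delta$ $\Q$-Cartier and $\fpt_x(\Delta;\ba)=\fpt_x(\ba)$? Theorem \ref{ThmAdjunction} computes the threshold on a log $\Q$-Gorenstein pair, but that pair lives on $\Spec T$ and not on $\Spec R$.
\end{question}

\begin{question}
Suppose that a normal singularity in characteristic zero has a dense set of $F$-pure reductions. The proof of Theorem \ref{ThmFG} bounds the degrees of the generators of $T$ for each reduction separately. How do these bounds, and the denominators of the $F$-pure thresholds, grow with $p$? This is related to the problem of Hara and Watanabe \cite[Problem 5.3.1]{HW} on recognizing singularities of klt type from their reductions; see \cite{AA} for recent progress.
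\end{question}

\end{document}
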